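\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Regularity of the contact set]{Regularity of the contact set in one-phase free-boundary problems with degeneracy}
\author{Claude}
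\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider local minimizers of $\int |\nabla u|^2+\dist(x,\Gamma)^{2\gamma}\chi_{\{u>0\}}\,dx$, where $\gamma>0$ and $\Gamma\subset\R^n$ is a $C^{1,\alpha}$ hypersurface. McCurdy proved that the non-degenerate part of the contact set $\partial\{u>0\}\cap\Gamma$ is $(n-2)$-rectifiable. We improve rectifiability to regularity. There is a sharp threshold $\gamma_*\in(\frac12,1)$ such that for $\gamma<\gamma_*$ the whole contact set is an $(n-2)$-dimensional $C^{1,\alpha}$ submanifold outside a closed set of locally finite $(n-3)$-dimensional Minkowski content. The exponent $\alpha$ is optimal. For $\gamma\ge\gamma_*$ the top stratum is the union of such a submanifold and a set of double points. For $\gamma>\gamma_*$ we show that every double point has a unique blow-up and that these points lie locally on a $C^{1,\sigma}$ submanifold of dimension $n-2$.
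\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The regularity theory for the functional
\begin{equation}\label{e:J}
J_Q(u,\Omega):=\int_\Omega|\nabla u|^2+Q^2\chi_{\{u>0\}}\,dx
\end{equation}
begins with Alt and Caffarelli \cite{AC81}. If $Q$ is H\"older continuous and bounded away from zero, the free boundary $\partial\{u>0\}$ of a minimizer is a $C^{1,\sigma}$ hypersurface outside a small closed set, whose size was estimated in \cite{Wei99,EE19}. Weights which vanish arise in the theory of water waves \cite{VW11,AL12}, and at their zeros the classical theory does not apply.

McCurdy \cite{McC20} studied the weights $Q=\dist(\cdot,\Gamma)^\gamma$, $\gamma>0$. Here $\Gamma\ni0$ is a $k$-dimensional $(1,M)$-$C^{1,\alpha}$ submanifold of $\R^n$: in the unit ball about each of its points, it is the graph over the tangent plane of a map $f$ with $[Df]_\alpha\le M$. We take $n\ge2$ and $0<\alpha<1$. A function $u\ge0$ is an \emph{$\epsilon_0$-local minimizer} in $B_2$ if $J_Q(u,B_2)\le J_Q(v,B_2)$ for all $v\in u+W^{1,2}_0(B_2)$ with
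\[
\|\nabla(u-v)\|_{L^2}^2+\|\chi_{\{u>0\}}-\chi_{\{v>0\}}\|_{L^1}<\epsilon_0 .
\]
Throughout, we write
\[
\beta:=1+\gamma,\qquad \cS:=\partial\{u>0\}\cap\Gamma\cap B_2,\qquad u_{x,r}(z):=r^{-\beta}u(x+rz).
\]
We call $\cS$ the \emph{contact set}. A \emph{blow-up} at $x\in\cS$ is a limit of $u_{x,r}$ along a sequence $r\to0$, and $x$ is a \emph{cusp} if its blow-ups vanish. The stratum $\cS^j$ consists of the points at which no blow-up is invariant along a $(j+1)$-plane. We say that $u$ is $(j,\epsilon)$-symmetric in $B_r(x)$ if $u_{x,r}$ is within $\epsilon$ in $L^2(B_1)$ of a homogeneous function invariant along a $j$-plane, both being normalized in $L^2(\partial B_1)$. The quantitative stratum $\cS^j_\epsilon$ consists of those $x\in\cS$ such that $u$ is $(j+1,\epsilon)$-symmetric in no ball $B_r(x)\subset B_2$. The following is known.

\begin{theorem}\label{t:known}
Let $u$ be an $\epsilon_0$-local minimizer in $B_2$ with $\|\nabla u\|^2_{L^2}\le\Lambda$ and $\sup u\le A$.
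\begin{itemize}
\item[i.] (\cite[Theorem 1.3]{McC20}) Each $\cS^j$ is countably $j$-rectifiable, and for $0<r\le1$,
\[
\Vol(B_r(\cS^j_\epsilon\cap B_1))\le C(n,j,\epsilon,\gamma,\alpha,M,\epsilon_0,\Lambda,A)\,r^{n-j}.
\]
\item[ii.] (\cite{McC20}) If $k=n-1$, the points of $\cS$ which are not cusps form a countably $(n-2)$-rectifiable set of locally finite $(n-2)$-dimensional upper Minkowski content.
\item[iii.] (\cite{MN25}) If $\Gamma$ is an affine plane, there are no cusps.
\end{itemize}
\end{theorem}

Du, Yang and Yang \cite{DYY26} recently proved rectifiability and $\mathcal H^{n-2}$ bounds for cooperative systems and $C^{1,\mathrm{Dini}}$ hypersurfaces. Du, Pu and Yang \cite{DPY26} excluded cusps for variational water waves satisfying a gradient bound. To our knowledge, no result beyond rectifiability is available for the contact set when $n\ge3$. If $k\le n-2$, the contact set lies in the manifold $\Gamma$, whose dimension it can attain. We therefore concentrate on the case $k=n-1$.

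\subsection{Main results}

We first remove the flatness hypothesis from Theorem \ref{t:known}(iii).

\begin{lemma}\label{l:nocusps}
For every $0\le k\le n-1$, no blow-up at a point of $\cS$ vanishes identically.
\end{lemma}

From now on $k=n-1$. Let $\theta_0:=\pi/(2\beta)$ and $K:=\{(s,t):|t|<s\tan\theta_0\}$, and define
\[
U(s,t):=\frac{\sin^\gamma\theta_0}{\beta}\operatorname{Re}(s+it)^\beta\ \text{ in }K,\qquad U:=0\ \text{ outside }K .
\]
Then $|\nabla U|=|t|^\gamma$ on $\partial K$. Let $\nu$ be a unit normal to $\Gamma$ at $x$ and let $e\in T_x\Gamma$ be a unit vector. We call $z\mapsto U(z\cdot e,z\cdot\nu)$ a \emph{wedge} and $z\mapsto U(|z\cdot e|,z\cdot\nu)$ a \emph{double wedge}, with direction $e$. Let $\cR$, respectively $\cD$, be the set of points of $\cS$ at which some blow-up is a wedge, respectively a double wedge.

\begin{theorem}\label{t:main}
There is an absolute constant $\gamma_*\in(\frac12,1)$ with the following property. Let $\gamma>0$, let $\Gamma\ni0$ be a $(1,M)$-$C^{1,\alpha}$ hypersurface, and let $u$ be an $\epsilon_0$-local minimizer in $B_2$. Then the following hold for some $\sigma(n,\gamma,\alpha)>0$.
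\begin{enumerate}
\item $\cS$ is the disjoint union of $\cR$, $\cD$ and $\cS^{n-3}$.
\item $\cR$ is open in $\cS$ and is an $(n-2)$-dimensional $C^{1,\alpha}$ submanifold. Near each point of $\cR$ we have $u=U(\Xi_1,\Xi_n)$, where $\Xi$ is a $C^{1,\sigma}$ diffeomorphism taking $\Gamma$ to a hyperplane.
\item If $\gamma<\gamma_*$, then $\cD=\emptyset$ and
\[
\Vol\big(B_r((\cS\setminus\cR)\cap B_1)\big)\le C(n,\gamma,\alpha,M,\epsilon_0)\,r^3\qquad\text{for }0<r\le1 .
\]
\item If $\gamma>\gamma_*$, then near each of its points $\cD$ is contained in an $(n-2)$-dimensional $C^{1,\sigma}$ submanifold.
\item At every point of $\cR$, and at every point of $\cD$ if $\gamma\ne\gamma_*$, the blow-up is unique and $u_{x,r}$ converges to it in $L^\infty(B_1)$ at the rate $r^\sigma$. If $\gamma=\gamma_*$, the blow-up is unique at $\mathcal H^{n-2}$-almost every point of $\cD$.
\end{enumerate}
\end{theorem}

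The range in (3) includes the exponent $\gamma=\frac12$ of gravity waves.

\begin{corollary}
If $n=3$ and $\gamma\le\frac12$, then $\cS\cap B_1$ is a one-dimensional $C^{1,\alpha}$ submanifold outside at most $C(\gamma,\alpha,M,\epsilon_0)$ points. Along this submanifold, the free boundary consists of two $C^{1,\sigma}$ sheets meeting at the angle $\pi/\beta$.
\end{corollary}

\begin{lemma}[Sharpness]\label{l:sharp}
Let $n\ge3$.
\begin{enumerate}
\item For every $\gamma\ge\gamma_*$, the set $\cD$ can be an $(n-2)$-plane. Thus Theorem \ref{t:main}(3) holds exactly for $\gamma<\gamma_*$.
\item For every $\gamma>0$, the set $\cR$ can fail to be $C^{1,\alpha'}$ for all $\alpha'>\alpha$.
\item For $\gamma=1$, the set $\cS^{n-3}$ can be an $(n-3)$-plane.
\end{enumerate}
\end{lemma}

\begin{remark}
We do not know whether Theorem \ref{t:main}(4), or uniqueness at every double point, holds at the single exponent $\gamma=\gamma_*$. Nor do we know whether the power $r^3$ is attained for some $\gamma<\gamma_*$.
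\end{remark}

\subsection{Strategy and Organization}

The proof is an improvement of flatness in the spirit of De Silva \cite{DS11}. As in the work of De Silva and Roquejoffre on the thin one-phase problem \cite{DSR12}, flatness is measured by translating a two-dimensional solution. Wedges are singular along their edges, so we must prevent the deviation from concentrating there. This difficulty, and the use of strict minimality \cite{HS85} and weighted supremum norms against it, are familiar from the work of Simon \cite{Sim93,Sim94} and Sz\'ekelyhidi \cite{Sze20} on cylindrical tangent cones. We handle it by a blow-up argument and two Liouville theorems. Double wedges present a second difficulty: their halves can rotate against each other, and the linearized problem does not see the resulting overlap. We show that such a rotation would push the Weiss energy below the density.

Section \ref{s:prelim} collects known estimates and proves Lemma \ref{l:nocusps}. Section \ref{s:wedges} classifies the blow-ups in the top stratum and identifies $\gamma_*$. Section \ref{s:linear} treats the linearized problem, and Section \ref{s:flat} proves the improvement of flatness. Section \ref{s:proof} iterates it, and Section \ref{s:optimal} raises the regularity of $\cR$ to $C^{1,\alpha}$. Section \ref{s:contain} proves Theorem \ref{t:main}(3), using Theorem \ref{t:known}(i), and Lemma \ref{l:sharp}.

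\section{Preliminaries}\label{s:prelim}

We write $x=(x_1,y,x_n)$ with $y\in\R^{n-2}$, and we call a vector \emph{horizontal} if it is orthogonal to $e_n$. The functional \eqref{e:J} with $Q=|x_n|^\gamma$ is denoted by $J_0$. We often use the identity
\begin{equation}\label{e:lattice}
J_Q(v\vee w)+J_Q(v\wedge w)=J_Q(v)+J_Q(w).
\end{equation}

\subsection{Minimizers and local minimizers}

We call $u\ge0$ a \emph{minimizer} in $\Omega$ if it minimizes $J_Q$, for its own boundary values, on every open set compactly contained in $\Omega$. By truncation, competitors for a locally bounded $u$ may be taken bounded and non-negative.

\begin{lemma}\label{l:scale}
An $\epsilon_0$-local minimizer is a minimizer in each ball $B\subset B_2$ for which $(1+6\sup_BQ^2)|B|<\epsilon_0$.
\end{lemma}

\begin{proof}
Let $H$ be the harmonic replacement of $u$ in $B$. Put $I=\int_B|\nabla(u-H)|^2$ and $m=\int_BQ^2$. If $I>m$, then $u+t(H-u)$ with $t=\sqrt{m/I}<1$ is admissible. This gives $(2t-t^2)I\le m=t^2I$, which is false. Hence $I\le m$. If now $v$ is a competitor with $J_Q(v,B)<J_Q(u,B)$, then $\int_B|\nabla(v-H)|^2\le2m$. So $\int_B|\nabla(u-v)|^2\le6m$ and $v$ is admissible, a contradiction.
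\end{proof}

The next theorem is classical. Items (1)--(3) are in \cite[Sections 2, 3 and 5]{AC81}; see also \cite{Vel23}. Item (4) is the regularity of flat free boundaries \cite[Theorem 8.1]{AC81}, \cite[Theorem 1.1]{DS11}, combined with Schauder estimates. The flatness it requires follows from uniform convergence and (2).

\begin{theorem}\label{t:AC}
Let $u$ and $u_j$ be minimizers for continuous weights $Q,Q_j\ge0$.
\begin{enumerate}
\item $u$ is locally Lipschitz and subharmonic. It is harmonic in every ball in which $\{u=0\}$ is null. If $u(x)=0$, then $|\nabla u|\le C(n)\sup_{B_r(x)}Q$ in $B_{r/2}(x)$.
\item If $\sup_{B_r(x)}u\le c(n)\,r\inf_{B_r(x)}Q$, then $u=0$ in $B_{r/2}(x)$.
\item If $Q_j\to Q$ locally uniformly, every locally uniform limit of the $u_j$ is a minimizer for $Q$.
\item Let $u_j\to u$ and $Q_j\to Q$ uniformly near $x\in\partial\{u>0\}$, where the $Q_j$ are uniformly Lipschitz and $Q(x)>0$. Suppose that near $x$ the function $u$ is the positive part of a smooth function with non-zero gradient. Then for large $j$, in a fixed neighborhood of $x$, the sets $\{u_j>0\}$ are supergraphs of functions bounded in $C^{1,\sigma_0}$, the $u_j$ are bounded in $C^{1,\sigma_0}(\overline{\{u_j>0\}})$, and $|\nabla u_j|=Q_j$ on $\partial\{u_j>0\}$. Here $\sigma_0=\sigma_0(n)>0$.
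\end{enumerate}
\end{theorem}

All our arguments are local. After rescaling and changing $\Gamma$ far away, we may assume that $\Gamma$ lies in the graph of a $1$-Lipschitz function on $\R^{n-1}$, in some coordinates, and equals this graph if $k=n-1$. We write $d=\dist(\cdot,\Gamma)$. We denote by $[\Gamma]_\alpha$ the $C^\alpha$ seminorm of the unit normal $\nu$; it is multiplied by $r^\alpha$ in passing from $u$ to $u_{x,r}$.

\begin{definition}
$\cM_\delta(\Omega)$ is the class of minimizers in $\Omega$ for a weight $Q=d^\gamma$ such that $|d-|x_n||\le\delta$ in $\Omega$.
\end{definition}

If $u\in\cM_\delta$ and $x_n=0$, then $u_{x,r}\in\cM_{\delta/r}$ on the rescaled domain.

\subsection{Weiss Density}

Let
\[
W(u,x,r):=r^{-n-2\gamma}\Big(J_Q(u,B_r(x))-\frac\beta r\int_{\partial B_r(x)}u^2\Big),
\]
and let $W_0$ be the same quantity for $J_0$. We omit $x$ when $x=0$. We use the following facts from \cite[Sections 4 and 5]{McC20}. For $x\in\cS$, the function
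\begin{equation}\label{e:weiss}
r\mapsto W(u,x,r)+C(n,\gamma,\alpha)[\Gamma]_\alpha r^\alpha
\end{equation}
is non-decreasing. If $\Gamma$ is flat, it is constant only if $u$ is $\beta$-homogeneous about $x$. Every blow-up at $x$ is $\beta$-homogeneous, and its Weiss energy with respect to $T_x\Gamma$ equals $W(u,x,0^+)$. We write $\Theta$ for the Weiss energy of a wedge. Thus $\Theta=\int_{B_1}|x_n|^{2\gamma}\chi_{\{U(x_1,x_n)>0\}}>0$, and a double wedge has energy $2\Theta$.

\subsection{Non-degeneracy}

The following estimate holds for all $k$ and implies Lemma \ref{l:nocusps}.

\begin{lemma}\label{l:nondeg}
There is $c(n,\gamma)>0$ such that if $u$ is a minimizer for $Q=d^\gamma$ in $B_r(x)$ and $u\le cr^\beta$ there, then $u=0$ in $B_{r/2}(x)$.
\end{lemma}

\begin{proof}
We may take $B_r(x)=B_1$. Let $r_j=\frac12+2^{-j-1}$ and $m_j=\sup_{B_{r_j}}u$. Put $\rho=2^{-j-3}$ and $t=Cm_j^{1/\beta}$, with $C$ large. Suppose that $t\le\rho$. By Theorem \ref{t:AC}(2), $u$ vanishes on $B_{r_j-\rho}\cap\{d\ge2t\}$. The set $\{d<2t\}$ fills at most a fraction $Ct/\rho$ of any ball of radius $\rho$. The mean value inequality therefore gives
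\[
m_{j+1}\le Cm_jt/\rho\le C2^jm_j^{1+1/\beta}.
\]
If $t>\rho$, this inequality is trivial. It follows that $m_j\to0$ when $m_0$ is small.
\end{proof}

\section{Wedges and Double Wedges}\label{s:wedges}

\subsection{A calibration}

In polar coordinates, $U_s=\sin^\gamma\theta_0\,r^\gamma\cos\gamma\theta$, which is comparable to $s^\gamma$ in $K$. Hence for $\mu\ge0$ and $t\in\R$ there is a unique $S(\mu,t)\ge|t|\cot\theta_0$ with $U(S(\mu,t),t)=\mu$. The function $S$ is continuous, smooth away from $(0,0)$, and uniformly Lipschitz in $t$. Put $(\xi_1,\xi_2)(\mu,t):=\nabla U(S(\mu,t),t)$, the gradient being taken from inside $K$. For a horizontal unit vector $e$, define the \emph{excess}
\[
\cE_e(v,\Omega):=\int_{\Omega\cap\{v>0\}}|\nabla v-\xi_1(v,x_n)e-\xi_2(v,x_n)e_n|^2\,dx .
\]
If $v=U(\Psi,x_n)$, the integrand equals $U_s(\Psi,x_n)^2|\nabla\Psi-e|^2$. The next lemma is Weierstrass's classical field construction, applied to the translates of $U$.

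\begin{lemma}\label{l:calib}
Let $v\in W^{1,2}(B_R)$ be bounded and non-negative.
\begin{enumerate}
\item $J_0(v,B_R)-\cE_e(v,B_R)$ depends only on the trace of $v$. In particular, wedges minimize $J_0$.
\item If $v=U(\Psi,x_n)$ on $\partial B_R$, then
\[
R^{n+2\gamma}(W_0(v,R)-\Theta)=\cE_e(v,B_R)-\frac2R\int_{\partial B_R}\int_{x\cdot e}^{\Psi(x)}U_s(s,x_n)^2(s-x\cdot e)\,ds\,d\mathcal H^{n-1}.
\]
\item Let $v$ be continuous with $\cE_e(v,\Omega)=0$, where $\Omega$ is open and convex. Then each component of $\{v>0\}$ has the form $\Omega\cap\{U(x\cdot e+b,x_n)>0\}$, and $v=U(x\cdot e+b,x_n)$ on it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_i(\mu,t)=2\int_0^\mu\xi_i(\mu',t)\,d\mu'$. These functions are $C^1$, because $|\partial_t\xi|\le CS^{\gamma-1}$ and $S\ge c\mu^{1/\beta}$. The equation $\Delta U=0$ reads $\xi\cdot\partial_\mu\xi+\partial_t\xi_2=0$, and $|\xi(0,t)|=|t|^\gamma$. Hence $\partial_tA_2=|t|^{2\gamma}-|\xi|^2$. Expanding the square, we find that the integrands of $J_0$ and $\cE_e$ differ by $\Div(A_1(v,x_n)e+A_2(v,x_n)e_n)$. This proves (1). It also gives
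\[
R^{n+2\gamma}W_0(v,R)=\cE_e(v,B_R)+\frac1R\int_{\partial B_R}H(v,x),\qquad H(\mu,x):=A_1\,x\cdot e+A_2\,x_n-\beta\mu^2 .
\]
Euler's identity $\beta\mu=\xi_1S+\xi_2t$ yields $\partial_\mu H=2\xi_1(x\cdot e-S)$. Subtract the same formula for $U(x\cdot e,x_n)$ and substitute $\mu=U(s,x_n)$ to obtain (2).

In (3), the function $S(v,x_n)-x\cdot e$ is a constant $b$ on each component. The component is then open and relatively closed in the convex set $\Omega\cap\{U(x\cdot e+b,x_n)>0\}$.
\end{proof}

\subsection{Classification}

In the plane, fix $\theta_1\in\frac\pi2\mathbb Z$ and use the conformal coordinate $Z=Z_1+iZ_2=\rho e^{i\vartheta}$, where $\rho=r^\beta/\beta$ and $\vartheta=\beta(\theta-\theta_1)$. After we divide $v$ by $|\sin(\theta_1+\theta_0)|^\gamma$, the functional $J_0$ becomes a constant multiple of
\[
\int|\nabla v|^2+\omega(\vartheta)\chi_{\{v>0\}}\,dZ,\qquad \omega(\vartheta)=\Big|\frac{\sin(\theta_1+\vartheta/\beta)}{\sin(\theta_1+\theta_0)}\Big|^{2\gamma}.
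\]
For $v=(Z_1+g)_+$, the integrand equals
\begin{equation}\label{e:planar}
(|\nabla g|^2+\omega-1)\chi_{\{v>0\}}+2\,\partial_{Z_1}v .
\end{equation}

\begin{lemma}\label{l:class}
A non-zero $\beta$-homogeneous minimizer $v$ of $J_0$ which is invariant along an $(n-2)$-plane is a wedge or a double wedge.
\end{lemma}

\begin{proof}
The function $v$ vanishes to order exactly $\beta>1$ at each point of the plane, so the plane is horizontal by Theorem \ref{t:AC}(2). We may thus assume that $v=v(x_1,x_n)$. Cutting off competitors on long cylinders shows that $v$ is a minimizer in $\R^2$.

By Theorem \ref{t:AC}(1) and the strong maximum principle, the components of $\{v>0\}$ are sectors $\{|\theta-\theta_1|<\theta_0\}$, no two of which share a ray. On each of them $v$ is a multiple of $r^\beta\cos\beta(\theta-\theta_1)$. By the gradient bound, no boundary ray is horizontal. The condition $|\nabla v|=|x_n|^\gamma$ on the two rays determines the multiple and gives $|\sin(\theta_1-\theta_0)|=|\sin(\theta_1+\theta_0)|$. Hence $\theta_1\in\frac\pi2\mathbb Z$.

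It remains to exclude $\theta_1=\pm\frac\pi2$, which for $\gamma=\frac12$ is the Stokes corner. In this case $v=Z_1$ and $\omega>1$ on $\{|\vartheta|<\frac\pi2\}$. Replace $v$ there by $(Z_1-g)_+$, where $g=\min\{1,(1-\log\rho/\log L)_+\}$. By \eqref{e:planar}, the energy changes by at most
\[
\frac{\pi}{\log L}-\int_{\{\rho<1,\ |\vartheta|<\pi/2\}}(\omega-1),
\]
which is negative for large $L$.
\end{proof}

Since $\Theta\neq2\Theta$, Lemmas \ref{l:nocusps} and \ref{l:class} prove Theorem \ref{t:main}(1).

\subsection{The threshold}

\begin{lemma}\label{l:threshold}
There is $\gamma_*\in(\frac12,1)$ such that $D:=U(|x_1|,x_n)$ minimizes $J_0$ if and only if $\gamma\ge\gamma_*$. If $\gamma>\gamma_*$, there is a function $\varpi$ on $\R^2$, positive almost everywhere on $\{D=0\}$, such that for every disc $B$ and every bounded $v\ge D$ with $v-D\in W^{1,2}_0(B)$,
\begin{equation}\label{e:strict}
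J_0(v,B)-J_0(D,B)\ge\int_{\{v>0=D\}}\varpi .
\end{equation}
\end{lemma}

\begin{proof}
Minimality in $\R^n$ and in $\R^2$ are equivalent, by slicing in one direction and cutting off in the other. So let $n=2$. For any competitor $v$, the function $v\wedge D$ is a sum of competitors for the two wedges, with disjoint positivity sets. Hence $J_0(v\wedge D)\ge J_0(D)$, and by \eqref{e:lattice} it suffices to consider $v\ge D$.

The coordinate $Z$ maps each half-plane $\{\pm x_1>0\}$ onto the abstract sector $C_\gamma=\{|\vartheta|<\beta\pi/2\}$, with weight $\omega_\gamma=|\sin(\vartheta/\beta)/\sin\theta_0|^{2\gamma}$. It turns $D$ into $P:=Z_1\chi_{\{|\vartheta|<\pi/2\}}$. Using even reflection in $x_1$, we see that $D$ is a minimizer if and only if
\[
F_\gamma(v):=\int_{C_\gamma}|\nabla v|^2-|\nabla P|^2+\omega_\gamma\chi_{\{v>0=P\}}\ \ge0
\]
whenever $v-P\in W^{1,2}(C_\gamma)$ is non-negative and bounded, with bounded support. No condition is imposed on $\partial C_\gamma$.

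\emph{Monotonicity.} We have $\omega_\gamma(\pi/2)=1$, and $\partial_\vartheta\log\omega_\gamma=\frac{2\gamma}{\beta}\cot(\vartheta/\beta)$ is strictly increasing in $\gamma$ for $0<\vartheta<\beta\pi/2$. Let $\gamma'<\gamma$ and extend $\omega_{\gamma'}$ by zero to $C_\gamma$. Then $\omega_\gamma>\omega_{\gamma'}$ on $\{|\vartheta|>\pi/2\}$, and
\[
F_\gamma(v)\ge F_{\gamma'}(v|_{C_{\gamma'}})+\int_{\{v>0=P\}}(\omega_\gamma-\omega_{\gamma'}).
\]
Thus minimality for $\gamma'$ implies minimality and \eqref{e:strict} for $\gamma$. The set of minimizing exponents is closed by Theorem \ref{t:AC}(3). It remains to show that it omits $\frac12$ and contains a number less than $1$. Write $\varphi=|\vartheta|-\pi/2$.

\emph{The exponent $\frac12$.} Let $\bar\rho=\rho/\sqrt2$ and $g=\min\{1,\bar\rho^{-1/3}\}$, and take $v=(Z_1+(g-\eta)_+)_+$. We estimate the three terms coming from \eqref{e:planar} as $\eta\to0$. First, $\int_{C_{1/2}}|\nabla g|^2=\pi/4$. Next, on $\{v>0=P\}$ we have $0\le\varphi\le\frac\pi4$ and $\sin\varphi\le g/\rho$, so that $\varphi\le\frac\pi4\min\{1,\bar\rho^{-4/3}\}$. Concavity gives $\omega_{1/2}-1\le\frac{2}{3\sqrt3}\varphi$. Hence
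\[
\int_{\{v>0=P\}}(\omega_{1/2}-1)\le\frac{2}{3\sqrt3}\cdot\frac{\pi^2}{16}\int_0^\infty\min\{1,\bar\rho^{-8/3}\}\,2\bar\rho\,d\bar\rho=\frac{\pi^2}{6\sqrt3}.
\]
Finally, $\partial C_{1/2}=\{Z_1=-|Z_2|\}$, so $2\int\partial_{Z_1}(v-P)\to-2\int_{-1}^1(1-|Z_2|)\,dZ_2=-2$. Since $\frac\pi4+\frac{\pi^2}{6\sqrt3}<2$, we have $F_{1/2}(v)<0$ for small $\eta$.

\emph{Exponents near $1$.} Let $f(\vartheta)$ be the odd function equal to $\sin\vartheta$ on $[0,\frac\pi2]$ and to $\cos(\varphi/\gamma)$ on $[\frac\pi2,\frac{\beta\pi}2]$. The field $X=f'e_\rho-fe_\vartheta$ is divergence free and tangent to $\partial C_\gamma$, and it equals $\nabla P$ on $\{P>0\}$. Therefore
\[
F_\gamma(v)\ge2\int X\cdot\nabla(v-P)+\int_{\{v>0=P\}}(\omega_\gamma-|X|^2)=\int_{\{v>0=P\}}(\omega_\gamma-|X|^2).
\]
Let $\frac12\le\gamma\le1$ and $\varphi\ge0$. Then $|X|^2=1+(\gamma^{-2}-1)\sin^2(\varphi/\gamma)$. By concavity, $\omega_\gamma\ge\sin(|\vartheta|/\beta)/\sin\theta_0\ge1+c\varphi$ with an absolute constant $c>0$. So $F_\gamma\ge0$ if $\gamma$ is close enough to $1$.
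\end{proof}

\section{The Linearized Problem}\label{s:linear}

Fix an exponent $a=a(\gamma)$ with
\begin{equation}\label{e:a}
\gamma<a<\min\{2\gamma,\gamma+\tfrac12\}.
\end{equation}
Let $(r,\theta)$ be polar coordinates for $(x_1,x_n)$, and let $\K=\{(x_1,x_n)\in K\}\subset\R^n$. The boundary of $\K$ consists of the \emph{edge} $\{r=0\}$ and two \emph{faces}. We also regard $U$ as the function $U(x_1,x_n)$ on $\R^n$. A \emph{Jacobi field} in $\Omega$ is a smooth function $w$ on $\Omega\cap\overline\K\setminus\{r=0\}$ such that $\partial_\theta w=0$ on the faces and
\[
\cL w:=\frac{\Div(U_s^2\nabla w)}{U_s^2}=w_{rr}+\frac{1+2\gamma}{r}w_r+\Delta_yw+\frac{\partial_\theta(\cos^2(\gamma\theta)\,w_\theta)}{r^2\cos^2(\gamma\theta)}=0 .
\]

\begin{lemma}\label{l:jacobi}
There is $\sigma_1(\gamma)\in(0,1)$ with the following property. If $w$ is a Jacobi field in $B_1$ and $|w|\le r^{-a}$, then there is an affine function $\lambda(y)$, with coefficients bounded by $C(n,\gamma)$, such that
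\[
|w-\lambda|\le C(n,\gamma)|x|^{1+\sigma_1}\quad\text{in }B_{1/2}.
\]
In particular, a Jacobi field in $\R^n$ with $|w|\le Cr^{-a}$ vanishes.
\end{lemma}

\begin{proof}
Note that $\cL r^{-b}=-b(2\gamma-b)r^{-b-2}$. By adding a small multiple of $r^{-2\gamma}$ and using Hopf's lemma, we may compare functions of size $o(r^{-2\gamma})$ with supersolutions depending only on $(r,y)$, ignoring the edge and the faces. Below, the ball shrinks by a small amount finitely many times, and $\kappa>0$ is a small constant.

\emph{Step 1: $w$ is bounded.} Suppose that $|w|\le Cr^{-b}$ with $0<b\le a$. Let $\psi=r^{1-b}$ if $b>1$, and $\psi=2-r$ if $b\le1$. Then $\cL\psi\le-cr^{-b}$, so $|y-y_0|^2r^{-b}+C\psi$ is a supersolution. Compare $\pm w$ with a multiple of it on $\{r<\kappa,\ |y-y_0|<\kappa\}$ and set $y=y_0$. This gives $|w|\le C\psi$. After finitely many repetitions, $|w|\le C$.

\emph{Step 2: the $y$-derivatives are bounded.} Fix a point with $r=r_0$, and translate so that its $y$-coordinate is $0$. On $\{|r-r_0|<\kappa,\ |y|<\kappa,\ y_1>0\}$, compare the part of $w$ which is odd in $y_1$ with a multiple of the supersolution $(r-r_0)^2+|y|^2+Cy_1(\kappa-y_1)$. This bounds $|\partial_{y_1}w|$ at the point. Since $y$-derivatives of Jacobi fields are Jacobi fields, all $y$-derivatives of order at most three are bounded.

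\emph{Step 3: expansion.} Fix $y$, and let $\bar w$ be the mean of $w$ with respect to $\cos^2(\gamma\theta)\,d\theta$. It is bounded and $(r^{1+2\gamma}\bar w_r)_r=O(r^{1+2\gamma})$. Hence $\bar w=w_0(y)+O(r^2)$, and $w_0$ is bounded in $C^2$ by Step 2.

Let $\varkappa\in(\beta,2\beta)$ solve $\varkappa\cot\varkappa\theta_0=-\gamma\tan\gamma\theta_0$. The function $\sin\varkappa\theta/\cos\gamma\theta$ is a Neumann eigenfunction of the angular part of $\cL$ with exactly one zero. So its eigenvalue $\varkappa^2-\gamma^2$ is the first non-zero one. Let $m(r)$ be the norm of $w-\bar w$ in $L^2(\cos^2(\gamma\theta)\,d\theta)$. Where $m>0$,
\[
m''+\frac{1+2\gamma}{r}m'-\frac{\varkappa^2-\gamma^2}{r^2}m\ge-C .
\]
Fix $0<\sigma_1<\min\{1,\varkappa-\beta\}$. The operator on the left sends $r^{1+\sigma_1}$ to $((\beta+\sigma_1)^2-\varkappa^2)r^{\sigma_1-1}\le-c$. Comparison gives $m\le Cr^{1+\sigma_1}$. Since $\cL(w-w_0)$ is bounded, local estimates on balls of radius $r/2$ give $|w-w_0|\le Cr^{1+\sigma_1}$. We take $\lambda$ to be the first-order Taylor polynomial of $w_0$.

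For the last claim, apply the estimate to $R^aw(R\,\cdot)$. This gives $|w|\le CR^{-a}$ in $B_{R/2}$ for every $R$.
\end{proof}

\begin{lemma}[Linearization]\label{l:linearize}
Let $\Omega\subset\{x_1>0\}$ be open, let $E_j\to0$, and let $\delta_j=o(E_j)$. Suppose that for each $\Omega'\Subset\Omega$ there is $C$ such that, for large $j$, we have $u_j\in\cM_{\delta_j}(\Omega')$ and
\[
U(x_1-CE_j,x_n)\le u_j\le U(x_1+CE_j,x_n)\quad\text{in }\Omega'.
\]
Then $\cE_{e_1}(u_j,\Omega')=O(E_j^2)$ for each $\Omega'\Subset\Omega$. Moreover, there are a subsequence and a Jacobi field $w$ in $\Omega$ such that, whenever $x^j\to x\in\Omega\cap\overline\K$,
\begin{equation}\label{e:lin}
u_j(x^j)=U\big(x^j_1+E_j(w(x)+o(1)),\,x^j_n\big).
\end{equation}
\end{lemma}

\begin{proof}
Near a point outside $\overline\K$, the $u_j$ vanish for large $j$. So it suffices to work near a point of $\Omega\cap\overline\K$. By Theorem \ref{t:AC}(4) or interior estimates, $\nabla u_j-\nabla U\to0$ uniformly on $\overline{\{u_j>0\}}$ there, where $U$ is continued analytically across the faces. Since $U_s>0$, we may apply the partial hodograph transform of \cite{KN77}. Write $x'=(y,x_n)$ and define $g_j$ by $u_j(g_j(\mu,x'),x')=\mu$, with $\mu=0$ corresponding to the free boundary. Then $g_j\to S$ in $C^1$.

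The Dirichlet integral becomes $\int F(\nabla g_j)$, where $F(p)=(1+|p'|^2)/p_1$. Thus
\[
\Div DF(\nabla g_j)=0\ \text{ for }\mu>0,\qquad F_{p_1}(\nabla g_j)=-|\nabla u_j|^2=-Q_j^2\ \text{ on }\mu=0 .
\]
The function $S$ solves the same problem with $|x_n|^{2\gamma}$ in place of $Q_j^2$. Moreover,
\begin{equation}\label{e:hess}
D^2F(p)[\zeta,\zeta]=2p_1^{-3}\big(\zeta_1^2+|p_1\zeta'-\zeta_1p'|^2\big)
\end{equation}
is positive definite. Hence the bounded functions $\hat w_j=(S-g_j)/E_j$ solve uniformly elliptic equations in divergence form, whose coefficients converge uniformly to $D^2F(\nabla S)$. Their conormal derivatives are $O(\delta_j/E_j)$, because $x_n\ne0$ on the faces.

The Caccioppoli and De Giorgi--Nash--Moser estimates bound $\hat w_j$ locally in $W^{1,2}$ and in a H\"older space, up to $\{\mu=0\}$. A subsequence converges uniformly to a weak solution $\hat w$ of the limiting conormal problem. Put $w=\hat w(U,x')$. By \eqref{e:hess}, this substitution turns the form $\int D^2F(\nabla S)[\nabla\hat w,\nabla\hat w]$ into $2\int U_s^2|\nabla w|^2$. So $w$ is a weak solution of the Neumann problem for $\cL$, and hence a Jacobi field. Both claims now follow from the identity $u_j=U(x_1+E_j\hat w_j(u_j,x'),x_n)$, which holds also where $u_j=0$.
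\end{proof}

\section{Improvement of Flatness}\label{s:flat}

In this section $N$ is the number of wedges. We assume that either $N=1$, or $N=2$ and $\gamma>\gamma_*$. We set $q:=2\beta+1$, so that $q>1+a$.

\begin{definition}
A \emph{frame} $\ell$ consists of $N$ functions $\ell_i(x)=x\cdot e^i+b_i$, where the $e^i$ are horizontal unit vectors. Let $\bar\ell=\max_i\ell_i$. Put $\tau(\ell)=0$ if $N=1$, and $\tau(\ell)=|e^1+e^2|+|b_1|+|b_2|$ if $N=2$. The \emph{standard frame} has $\bar\ell=x_1$ or $\bar\ell=|x_1|$, respectively. For $h>0$, let
\[
\phi_h^\pm(s):=(s\vee h)\pm h^{1+a}(s\vee h)^{-a}.
\]
We say that $u$ is \emph{$(\ell,h)$-flat} on a set if $U(\phi_h^-(\bar\ell),x_n)\le u\le U(\phi_h^+(\bar\ell),x_n)$ there.
\end{definition}

This allows a displacement of order $h$ near the edge, but only of order $h^{1+a}$ at unit distance from it. The condition weakens as $h$ increases. Under rescaling, $h$ behaves like a length. Note also that $|\ell_1+\ell_2|\le\tau(\ell)$ in $B_1$ when $N=2$.

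\begin{lemma}\label{l:elem}
\begin{enumerate}
\item If a minimizer $u$ is $(\ell,h)$-flat in $B_R$ and $h\le cR$, then
\[
U(\bar\ell-h,x_n)\le u\le U(\bar\ell+Ch,x_n)\quad\text{in }B_{R/2}.
\]
\item Let frames $\ell^j$ converge to the standard frame $\ell$, and let minimizers $u_j$ converge locally uniformly to $V=U(\bar\ell,x_n)$. Then, given $h>0$ and a compact set, $u_j$ is $(\ell^j,h)$-flat on that set for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\phi_h^-(s)\ge s-h$, and $\phi_h^+(s)\le s+(L+2)h$ for $s\ge-Lh$. If $\bar\ell(x)<-Lh$, then $u\le Ch^\beta$ in $B_{Lh}(x)$. For $L=L(n,\gamma)$ large, Lemma \ref{l:nondeg} gives $u(x)=0$.

(2) We argue near each point. On the support of $V$, the upper barrier is strictly larger than $V$. Near any other point, $u_j=0$ for large $j$ by Lemma \ref{l:nondeg}. Where $V>0$, the lower barrier is strictly smaller than $V$. Near any other point it vanishes for large $j$, because $\phi_h^-(s)<s$ for $s>0$ and $\phi_h^-(s)=0$ for $s\le h$.
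\end{proof}

\subsection{A Liouville theorem}

\begin{lemma}\label{l:liouville}
If $u$ minimizes $J_0$ in $\R^n$ and is $(\ell,1)$-flat in $\R^n$ for the standard frame, then $u=V:=U(\bar\ell,x_n)$.
\end{lemma}

\begin{proof}
Let $\overline u=\sup_yu$ and $\underline u=\inf_yu$. These functions of $z=(x_1,x_n)$ are $(\ell,1)$-flat, and they are locally Lipschitz by Theorem \ref{t:AC}(1). We claim that for every disc $B\subset\R^2$ and every Lipschitz function $T\ge0$,
\begin{equation}\label{e:env}
\begin{aligned}
T\ge\overline u\text{ on }\partial B&\implies J_0(T\vee\overline u,B)\le J_0(T,B),\\
T\le\underline u\text{ on }\partial B&\implies J_0(T\wedge\underline u,B)\le J_0(T,B).
\end{aligned}
\end{equation}
To see this, let $\tilde T=T+(|y|-L)_+(\overline u-T)_+$ on the cylinder $B\times\{|y|<L+1\}$. Then $\tilde T\ge\overline u$ on the boundary of the cylinder. If $u'$ is a translate of $u$ in $y$, then minimality and \eqref{e:lattice} give $J_0(\tilde T\vee u')\le J_0(\tilde T)$. Repeat this along a dense sequence of translations. By lower semicontinuity, $J_0(T\vee\overline u)\le J_0(\tilde T)$ on the cylinder. Dividing by $L^{n-2}$ and letting $L\to\infty$ gives the first implication. The second is proved in the same way.

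Let $\eta\in C_c^\infty(\{\frac12<|z|<2\})$ be non-negative with $\eta=1$ on $\{|z|=1\}$, and put
\[
T^\pm=U\big(\bar\ell\pm C_1R^{-a}\eta(z/R),\,x_n\big).
\]
Let $R$ be large. By Lemma \ref{l:elem}(1), $\bar\ell\ge cR$ at the points of $\partial B_R$ where $\overline u$ or $V$ is positive. Hence $T^-\le\underline u\le\overline u\le T^+$ on $\partial B_R$ for a suitable $C_1$. Lemma \ref{l:calib}(1), applied to each wedge, gives $J_0(T^\pm,B_{2R})-J_0(V,B_{2R})\le CR^{2\gamma-2a}$. Let $v$ equal $T^+\vee\overline u$ in $B_R$ and $T^+$ elsewhere. Then $v\ge V$, and $v=V\vee\overline u$ in $B_{R/2}$. By \eqref{e:env} and \eqref{e:a},
\[
J_0(v,B_{2R})-J_0(V,B_{2R})\le CR^{2\gamma-2a}\to0\quad\text{as }R\to\infty .
\]

If $N=1$, it follows that $\cE_{e_1}(V\vee\overline u,\R^2)=0$. Flatness forces $b=0$ in Lemma \ref{l:calib}(3), so $\overline u\le V$. If $N=2$, then \eqref{e:strict} shows that $\overline u=0$ on $\{V=0\}$. The function $\overline u-V$ is subharmonic in $\{V>0\}$, vanishes on the boundary, and is $O(|z|^{\gamma-a})$ at infinity. Again $\overline u\le V$.

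For $N=1$, the same argument with $T^-\wedge\underline u$ gives $\cE_{e_1}(V\wedge\underline u,\R^2)=0$, and so $\underline u\ge V$. It uses only the lower flatness bound. Hence for $N=2$ it applies to each of the two wedges.
\end{proof}

\subsection{The improvement}

\begin{lemma}\label{l:improve}
There are $\rho,\eta\in(0,\frac14)$ and $C$, depending on $n$ and $\gamma$, with the following property. Let $h\le\eta$, and let $u\in\cM_{h^q}(B_1)$ be $(\ell,h)$-flat in $B_1$, where $|b_i|\le\eta$ and $\tau(\ell)\le\eta h$. Then $u$ is $(\tilde\ell,\rho h/2)$-flat in $B_\rho$ for a frame $\tilde\ell$ with $|\tilde e^i-e^i|+|\tilde b_i-b_i|\le Ch^{1+a}$.
\end{lemma}

\begin{proof}
The constants $\rho$ and $C$ are determined by Lemma \ref{l:jacobi}, as specified below. Suppose that $u_j,\ell^j,h_j$ are counterexamples with $\eta=1/j$, and let $E_j=h_j^{1+a}$. We pass to subsequences freely.

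For each $i$, use coordinates obtained by a horizontal rigid motion in which $\ell^j_i=x_1$. Their origin tends to $0$. Lemma \ref{l:linearize}, with $\Omega=B_1\cap\{x_1>0\}$, gives a Jacobi field $w_i$. Flatness and \eqref{e:lin} give $|w_i|\le x_1^{-a}\le Cr^{-a}$. Lemma \ref{l:jacobi} provides an affine function $\lambda_i(y)$, and we choose $\rho(n,\gamma)$ so small that
\begin{equation}\label{e:rho}
|w_i-\lambda_i|\le2^{-2-a}\rho\quad\text{in }\overline{B_\rho}.
\end{equation}
Let $\tilde\ell^j_i$ be $\ell^j_i+E_j\lambda_i$ divided by the length $1+O(E_j^2)$ of its gradient. This frame is within $CE_j$ of $\ell^j$.

By assumption, $(\tilde\ell^j,\rho h_j/2)$-flatness fails at some $x^j\in B_\rho$. We may suppose that $s_j:=\max_i\ell_i^j(x^j)=\ell^j_1(x^j)$, and we use the coordinates of $\ell^j_1$. Let $\tilde s_j=\max_i\tilde\ell^j_i(x^j)=s_j+O(E_j)$ and $R_j=s_j\vee h_j$. At $x^j$, either $u_j$ or the new lower barrier is positive. By Lemma \ref{l:elem}(1), $x^j$ is within $Ch_j$ of $\K$. So the nearest point $z^j$ of the edge satisfies $|x^j-z^j|\le CR_j$. There are three cases.

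\emph{Case 1: $R_j\ge c>0$.} By \eqref{e:lin} and \eqref{e:rho}, $u_j(x^j)=U(\tilde s_j+t_j,x^j_n)$ with $|t_j|\le(2^{-2-a}\rho+o(1))E_j$. The new barriers allow a displacement $(\rho/2)^{1+a}E_j\tilde s_j^{-a}\ge(2^{-1-a}\rho-o(1))E_j$. So flatness holds at $x^j$, a contradiction.

\emph{Case 2: $R_j\to0$ and $R_j/h_j\to\infty$.} The functions $(u_j)_{z^j,R_j}$ are flat with parameter $h_j/R_j$ on balls exhausting $\R^n$. We have $\tau(\ell^j)/R_j\to0$ and $h_j^q/R_j=o((h_j/R_j)^{1+a})$. Hence Lemma \ref{l:linearize} gives a Jacobi field in $\R^n$ with $|w|\le x_1^{-a}$. It vanishes by Lemma \ref{l:jacobi}. Scaling \eqref{e:lin} back gives $u_j(x^j)=U(s_j+o(E_js_j^{-a}),x^j_n)$. Since $\tilde s_j-s_j=o(E_js_j^{-a})$ and $\tilde s_j/s_j\to1$, flatness again holds at $x^j$.

\emph{Case 3: $R_j\le Ch_j$.} Since $\tau(\ell^j)+E_j=o(h_j)$, the frames $\ell^j$ and $\tilde\ell^j$, rescaled by $h_j$ about $z^j$, both converge to the standard frame. By Theorem \ref{t:AC}, the functions $(u_j)_{z^j,h_j}$ converge locally uniformly to a function satisfying the hypotheses of Lemma \ref{l:liouville}. The limit is therefore $V$. The points $(x^j-z^j)/h_j$ are bounded, so Lemma \ref{l:elem}(2) with parameter $\rho/2$ gives a contradiction.
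\end{proof}

\subsection{Alignment of the two wedges}

When $N=2$, Lemma \ref{l:improve} does not reproduce its hypothesis $\tau(\ell)\le\eta h$. The Weiss density restores it.

\begin{lemma}\label{l:align}
Let $N=2$ and $L,\eta>0$. There is $h_1(n,\gamma,L,\eta)>0$ with the following property. Let $h\le h_1$, and let $u\in\cM_{h^q}(B_1)$ be $(\ell,h)$-flat in $B_1$. If $\tau(\ell)\le Lh$ and $W(u,\frac12)\ge2\Theta-h^q$, then $\tau(\ell)\le\eta h$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $L$. Put $E=h^{1+a}$ and $\kappa=h^{(a-\gamma)/2}$. Let $0\le\zeta\le1$ vanish in $B_{1/2-\kappa}$ and equal $1$ on $\partial B_{1/2}$, with $|\nabla\zeta|\le C/\kappa$. Define
\[
T_i^\pm=U\big(\ell_i\pm(L+2)\zeta E(\ell_i\vee h)^{-a},\,x_n\big),\qquad v_i=(u\vee T_i^-)\wedge T_i^+ .
\]
Since $\bar\ell\ge-Lh$ and $\phi_h^-$ is non-decreasing, flatness gives $T_i^-\le u\le T_1^+\vee T_2^+$ on $\partial B_{1/2}$. Hence $v_1\vee v_2=u$ there. Also $|W-W_0|\le Ch^q$ at radius $\frac12$. Minimality and \eqref{e:lattice} now yield
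\begin{equation}\label{e:compare}
2\Theta-Ch^q\le W_0(v_1,\tfrac12)+W_0(v_2,\tfrac12)-W_0(v_1\wedge v_2,\tfrac12).
\end{equation}

\emph{Step 1: the excess of $v_i$.} Let $x\in B_{1/2}$ satisfy $T_i^+(x)>0$, and let $R=\ell_i(x)\vee h$. Then $x$ is within $CR$ of $\{\ell_i=x_n=0\}$. We claim that, for small $h$,
\begin{equation}\label{e:cacc}
\cE_{e^i}(u,B_{R/4}(x))\le C(h/R)^{2+2a}R^{n+2\gamma}.
\end{equation}
Otherwise there is a sequence of examples with $h\to0$ along which the required constant tends to infinity. If $R/h\to\infty$ along a subsequence, this contradicts Lemma \ref{l:linearize}, applied to $B_{R/2}(x)$ rescaled by $R$. If $R/h$ stays bounded, then by flatness $u$ has a zero within $Ch$ of $x$. Theorem \ref{t:AC}(1) then bounds the integrand by $Ch^{2\gamma}$, which is again a contradiction.

In $B_{R/4}(x)$, the integrand of $\cE_{e^i}(T_i^\pm,\cdot)$ is at most $CE^2R^{2\gamma-2a}(R^{-2}+\kappa^{-2})$. Almost everywhere, the integrand for $v_i$ equals that for one of $u,T_i^-,T_i^+$. It vanishes in $B_{1/2-\kappa}$ and where $T_i^+=0$. The rest of $B_{1/2}$ is covered by balls $B_{R/4}(x)$ as above, with at most $C(\kappa+R)R^{2-n}$ balls of each dyadic size $R\in[h,1]$. By \eqref{e:a},
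\[
\cE_{e^i}(v_i,B_{1/2})\le CE^2\sum_R(\kappa+R)R^{2\gamma-2a}\Big(1+\frac{R^2}{\kappa^2}\Big)\le C\kappa h^{2\beta}+C\kappa^{-2}E^2\le C\kappa h^{2\beta}.
\]

\emph{Step 2: the boundary terms.} On a fixed cap of $\partial B_{1/2}$ about $e^i/2$, we have $v_i=U(\Psi,x_n)$ with $|\Psi-x\cdot e^i-b_i|\le CE$. The inner integral in Lemma \ref{l:calib}(2) is non-negative everywhere. Hence
\[
W_0(v_i,\tfrac12)\le\Theta-cb_i^2+C\kappa h^{2\beta}.
\]
Where $v_1\wedge v_2>0$, we have $|\ell_1|+|x_n|\le Ch$ and $v_1\wedge v_2\le Ch^\beta$. So $\int_{\partial B_{1/2}}(v_1\wedge v_2)^2\le Ch^{2\beta+2}$. Inserting these bounds into \eqref{e:compare}, we obtain
\begin{equation}\label{e:overlap}
b_1^2+b_2^2+J_0\big(U(\ell_1\wedge\ell_2,x_n),B_{1/4}\big)\le C\kappa h^{2\beta}.
\end{equation}

\emph{Step 3: the overlap.} By \eqref{e:overlap}, $|b_i|\le Ch^\beta=o(h)$. Suppose that $m:=|e^1+e^2|\ge\eta h/2$. Then $n\ge3$, and in suitable horizontal coordinates $e^{1},e^2=\pm\sqrt{1-m^2/4}\,e_1+\frac m2e_2$. Thus $\ell_1\wedge\ell_2\ge\frac m2x_2-|x_1|-o(m)$. It follows that $U(\ell_1\wedge\ell_2,x_n)>0$ on $B_{1/4}\cap\{x_2>\frac18,\ |x_1|<cm,\ |x_n|<cm\}$. Integrating $|x_n|^{2\gamma}$ over this set shows that the left side of \eqref{e:overlap} is at least $cm^{2\beta}$. This is impossible for small $h$, since $\kappa\to0$.
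\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

In this section we prove parts (4) and (5), and part (2) with $C^{1,\sigma}$ in place of $C^{1,\alpha}$. We keep the convention on $N$ from Section \ref{s:flat}. Write $s_e(z)=z\cdot e$ if $N=1$, and $s_e(z)=|z\cdot e|$ if $N=2$.

\subsection{Decay}

\begin{lemma}[$\epsilon$-regularity]\label{l:decay}
There are $\epsilon_1>0$, $\sigma\in(0,\alpha)$ and $C$, depending on $n,\gamma,\alpha$, with the following property. Let $u$ be a minimizer in $B_2$ with $0\in\cS$, $\nu(0)=e_n$ and $[\Gamma]_\alpha\le\epsilon_1$. Suppose that $|u-U(s_{e_1},x_n)|\le\epsilon_1$ in $B_2$. If $N=2$, suppose also that $W(u,0^+)\ge2\Theta$. Then there is a horizontal unit vector $e$ with $|e-e_1|\le\frac12$ such that
\[
U\big(s_e(z)-C|z|^{1+\sigma},z_n\big)\le u(z)\le U\big(s_e(z)+C|z|^{1+\sigma},z_n\big)\quad\text{for }z\in B_{1/2}.
\]
\end{lemma}

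\begin{proof}
Take $\rho,\eta$ from Lemma \ref{l:improve}, and let $L=4/\rho$. Choose $0<\sigma\le\alpha/q$ with $\rho^\sigma\ge\frac12$. Put $u_j=u_{0,\rho^j}$ and $h_j=h_0\rho^{j\sigma}$. We fix $h_0$ small, and then $\epsilon_1$ small. Then $u_j\in\cM_{h_j^q}(B_1)$. If $N=2$, then \eqref{e:weiss} also gives $W(u_j,\frac12)\ge2\Theta-h_j^q$.

We claim that $u_j$ is $(\ell^j,h_j)$-flat in $B_1$ for some frame with $\tau(\ell^j)\le Lh_j$. For $j=0$ this holds with the standard frame, by Lemma \ref{l:elem}(2). Assume it for $j$. If $N=2$, Lemma \ref{l:align} gives $\tau(\ell^j)\le\eta h_j$. If $N=1$, then $|\ell^j_1(0)|\le Ch_j\le\eta$ by Lemma \ref{l:elem}(1), since $0\in\partial\{u_j>0\}$. So Lemma \ref{l:improve} applies. Put $\ell^{j+1}=\rho^{-1}\tilde\ell(\rho\,\cdot)$. Then $u_{j+1}$ is flat with parameter $h_j/2\le h_{j+1}$, and
\[
\tau(\ell^{j+1})\le\rho^{-1}(\eta h_j+Ch_j^{1+a})\le Lh_{j+1}.
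\]
This proves the claim.

The gradient of $\ell^j_1$ changes by at most $Ch_j$ at each step, so it converges to a vector $e$ with $|e-e_1|\le Ch_0$. Moreover, $|\max_i\ell^j_i-s_e|\le Ch_j$ in $B_1$. We conclude by applying Lemma \ref{l:elem}(1) at each scale.
\end{proof}

Let $\mathcal Z=\cS$ and $x_0\in\cR$ if $N=1$. Let $\mathcal Z=\cD$ and $x_0\in\cD$ if $N=2$. Choose a small $r_0$ such that $u_{x_0,r_0}$ is within $\epsilon_1/2$ in $B_3$ of a wedge, or of a double wedge. For all $x\in\mathcal Z$ near $x_0$, Lemma \ref{l:decay} applies to $u_{x,r_0}$ after a rotation. Thus there are unit vectors $e(x)\in T_x\Gamma$ such that, for $|z|<r_0/2$,
\begin{equation}\label{e:trap}
U\big(s_{e(x)}(z)-C|z|^{1+\sigma},z\cdot\nu(x)\big)\le u(x+z)\le U\big(s_{e(x)}(z)+C|z|^{1+\sigma},z\cdot\nu(x)\big).
\end{equation}
Constants may now depend on $r_0$. This shows that $\cR$ is open in $\cS$, and it proves the first assertion of (5).

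For the second assertion, let $\gamma=\gamma_*$. By Theorem \ref{t:known} and Lemma \ref{l:nocusps}, $\cD$ has an approximate tangent $(n-2)$-plane $\Pi$ at $\mathcal H^{n-2}$-almost every $x\in\cD$. Let $v$ be a blow-up at such a point, with coordinates chosen so that $\nu(x)=e_n$. Each $z\in\Pi$ is a limit of rescaled points of $\cD$, so \eqref{e:weiss} gives $W_0(v,z,R)\ge2\Theta$ for all $R$. As $v$ is homogeneous, $W_0(v,z,R)\to2\Theta$ when $R\to\infty$. By monotonicity this quantity is constant, and $v$ is homogeneous about $z$. Hence $v$ is invariant along $\Pi$. By Lemma \ref{l:class}, it is the double wedge with edge $\Pi$.

\subsection{The submanifold}

By Whitney's extension theorem there is a function $\mathfrak d\in C^{1,\alpha}$ with $\mathfrak d=0$ and $\nabla\mathfrak d=\nu$ on $\Gamma$. Define $\Psi:=S(u,\mathfrak d)$ on $\overline{\{u>0\}}$. Since $S$ is Lipschitz in its second variable, \eqref{e:trap} gives
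\begin{equation}\label{e:Psi}
|\Psi(z)-s_{e(x)}(z-x)|\le C|z-x|^{1+\sigma}
\end{equation}
for $x\in\mathcal Z$ and $z\in\overline{\{u>0\}}$ near $x_0$.

Let $x,x'\in\mathcal Z$, with $r=|x-x'|$ small. By \eqref{e:trap}, the ball $B_{cr}(x+re(x))$ lies in $\{u>0\}$. By \eqref{e:Psi}, the functions $s_{e(x)}(\cdot-x)$ and $s_{e(x')}(\cdot-x')$ differ by at most $Cr^{1+\sigma}$ on this ball. In particular both are positive there, and hence affine. When $N=2$, we choose the signs of the vectors $e(x)$ so that $e(x)\cdot e(x_0)>0$. Using also $\Psi(x')=0$, we obtain
\begin{equation}\label{e:whitney}
|e(x)-e(x')|\le C|x-x'|^\sigma,\qquad|(x'-x)\cdot e(x)|\le C|x-x'|^{1+\sigma}.
\end{equation}
By Whitney's theorem there is a $C^{1,\sigma}$ function which vanishes on $\mathcal Z$ near $x_0$ and has gradient $e(x)$ there. Its zero set meets $\Gamma$ transversally in an $(n-2)$-dimensional $C^{1,\sigma}$ submanifold containing $\mathcal Z$. This proves (4).

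Now let $N=1$, and choose coordinates with $x_0=0$, $e(0)=e_1$ and $\nu(0)=e_n$. The submanifold is a graph over the $y$-plane. By \eqref{e:trap}, for small $y_0$ the curve $\Gamma\cap\{y=y_0\}$ passes from $\{u=0\}$ to $\{u>0\}$ near $0$. So it meets $\cS$. Hence $\cS$ coincides with the submanifold near $0$.

\subsection{Straightening}

Let $z\in\overline{\{u>0\}}\setminus\cS$ be close to $0$, let $x$ be a nearest point of $\cS$, and let $r=|z-x|$. By \eqref{e:whitney}, $T_x\cS$ is the edge of the blow-up at $x$. So $(z-x)/r$ has distance $1$ from this edge. By \eqref{e:trap}, $u_{x,r}$ is within $Cr^\sigma$ of the blow-up in $B_2$. Theorem \ref{t:AC}(4), interior estimates and compactness give, for small $r$, uniform $C^{1,\sigma_0}$ bounds in $B_{1/2}((z-x)/r)$ for the set $\{u_{x,r}>0\}$ and for $u_{x,r}$ on it.

Since $S$ is smooth away from the origin, the function $z'\mapsto r^{-1}\Psi(x+rz')-z'\cdot e(x)$ is bounded in $C^{1,\min\{\sigma_0,\alpha\}}$ on that set. It is $O(r^\sigma)$ by \eqref{e:Psi}. By interpolation it is $O(r^\epsilon)$ in $C^{1,\epsilon}$ on a smaller ball, for some $\epsilon(n,\gamma,\alpha)\in(0,\sigma]$. Hence
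\[
|\nabla\Psi(z)-e(x)|\le Cr^\epsilon,\qquad[\nabla\Psi]_{\epsilon}\le C\ \text{ on }B_{cr}(z)\cap\overline{\{u>0\}} .
\]
Set $\nabla\Psi=e$ on $\cS$. Then $\Psi$ satisfies Whitney's $C^{1,\epsilon}$ conditions on $\overline{\{u>0\}}$. Indeed, for two points $z,z'$ with $|z-z'|<cr$ they follow from the second estimate. For other pairs they follow from the first estimate, \eqref{e:Psi} and \eqref{e:whitney}.

Extend $\Psi$ to a $C^{1,\epsilon}$ function, and let $\Xi=(\Psi,y,\mathfrak d)$. Since $D\Xi(0)=I$, this is a local diffeomorphism. On $\overline{\{u>0\}}$ we have $u=U(\Xi_1,\Xi_n)$. So $\Xi$ maps $\{u>0\}$ into $\K$ and $\partial\{u>0\}$ into $\partial\K$. For a small ball $B$ about $0$, the set $\Xi(\{u>0\})\cap B$ is then non-empty, open and relatively closed in the convex set $\K\cap B$. The two sets therefore coincide, and $u=U(\Xi_1,\Xi_n)$ in a neighborhood of $0$. We decrease $\sigma$ to $\epsilon$.

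\section{The Optimal Exponent}\label{s:optimal}

To complete the proof of Theorem \ref{t:main}(2), we show that $\Xi^{-1}$ is $C^{1,\alpha}$ along the edge. Let $\nu_\pm$ be the unit normals to the faces of $\K$, and put $B_0[p]=p_1I-e_1\otimes p-p\otimes e_1$. Since $U$ is harmonic in $\K$, a direct computation gives
\begin{equation}\label{e:B0}
\Div(B_0[\nabla v]\nabla U)=-U_s\,\cL v,\qquad\Div(B_0[\nabla v]\xi)=-\xi_1\Delta v\quad\text{for constant }\xi\in\R^n .
\end{equation}
We prove the next estimate by Simon's scaling method \cite{Sim97}. As in Section \ref{s:linear}, $r$ is the distance to the edge.

\begin{lemma}\label{l:schauder}
Let $0<\epsilon<\sigma_1$, and let $v\in C^1(\overline\K)$ with $[\nabla v]_\epsilon<\infty$. Suppose that, for a matrix field $F$,
\[
\Div\big((B_0[\nabla v]+F)\nabla U\big)=H\ \text{ in }\K,\qquad\nu_\pm\cdot\nabla v=G_\pm\ \text{ on the faces}.
\]
Then $[\nabla v]_\epsilon\le C\big([F]_\epsilon+[G_+]_\epsilon+[G_-]_\epsilon+\sup r^{1-\gamma-\epsilon}|H|\big)$.
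\end{lemma}

\begin{proof}
If not, there are solutions with $[\nabla v_j]_\epsilon=1$ whose data tend to zero in these seminorms. The problem is invariant under dilations and under translations in $y$. So we may assume that $|\nabla v_j(X_j)-\nabla v_j(X_j')|\ge\frac12$, where $|X_j-X_j'|=1$ and $X_j$ has $y=0$.

Let $A_j=B_0[\nabla v_j]+F_j$. Blowing up the equation at $0$ gives $\Div(A_j(0)\nabla U)=0$. We may therefore subtract the first-order Taylor polynomial of $v_j$ at $0$, together with $F_j(0)$ and $G_{j,\pm}(0)$. Then $|v_j|\le|X|^{1+\epsilon}$ and $|A_j|\le C|X|^\epsilon$.

If $X_j$ stays bounded, a subsequence of $v_j$ converges in $C^1_{\rm loc}(\overline\K)$ to a non-zero function $v$ with $|v|\le|X|^{1+\epsilon}$. By \eqref{e:B0}, it is a Jacobi field. Apply Lemma \ref{l:jacobi} in $B_R$. The affine part must vanish, so $|v|\le CR^{\epsilon-\sigma_1}|X|^{1+\sigma_1}$ in $B_{R/2}$. Letting $R\to\infty$ gives $v=0$, a contradiction.

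If $R_j=|X_j|\to\infty$, then at bounded distance from $X_j$,
\[
\Div\big((A_j-A_j(X_j))R_j^{-\gamma}\nabla U\big)=R_j^{-\gamma}\big(H_j-A_j(X_j):D^2U\big)=O(R_j^{\epsilon-1}).
\]
Along a subsequence, $R_j^{-\gamma}\nabla U(X_j+\cdot)$ tends to a constant $\xi$ with $\xi_1>0$. Subtract from $v_j(X_j+\cdot)$ its first-order Taylor polynomial at $0$ and pass to the limit. By \eqref{e:B0}, the limit is harmonic in $\R^n$, or in a half-space with zero Neumann data. It is $O(|X|^{1+\epsilon})$ and is not affine. This contradicts Liouville's theorem.
\end{proof}

Fix $\epsilon<\min\{\sigma,\sigma_1\}$ such that $\alpha/\epsilon$ is an integer. Let $\Phi=\Xi^{-1}$, let $\phi=\Phi_1$, and let $\mathbf n=\nabla\mathfrak d\circ\Phi$. Note that $\mathbf n\in C^\alpha$, since $\Phi$ is Lipschitz. Differentiating $\mathfrak d\circ\Phi=X_n$ shows that $D\Phi=P(\nabla\phi,\mathbf n)$, where $P$ is smooth near $(e_1,e_n)$ and $P(e_1+p,e_n)=I+e_1\otimes p$. Since $u\circ\Phi=U$, the equations for $u$ become
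\begin{equation}\label{e:pulled}
\Div\big((\det P)P^{-1}P^{-T}\nabla U\big)=0\ \text{ in }\K,\qquad|P^{-T}\nu_\pm|=g\ \text{ on the faces},
\end{equation}
near $0$, where $g=(d/|\mathfrak d|)^\gamma\circ\Phi$. Almost everywhere, $\nabla d$ is a unit normal to $\Gamma$ at the nearest point. Hence $|\mathfrak d|=d+O(d^{1+\alpha})$ and $\nabla|\mathfrak d|=\nabla d+O(d^\alpha)$. So $d/|\mathfrak d|=1+O(d^\alpha)$ has gradient $O(d^{\alpha-1})$, and $g\in C^\alpha$.

We iterate difference quotients, as in \cite[Section 5.3]{CC95}. For $\zeta$ parallel to the edge, write $\Delta_\zeta f=f(\cdot+\zeta)-f$. Suppose that
\begin{equation}\label{e:induct}
|\Delta_\zeta\nabla\phi|\le C|\zeta|^b\quad\text{in }\overline\K\text{ near }0,\text{ for all small }\zeta,
\end{equation}
where $b\le\alpha-\epsilon$. This holds for $b=\epsilon$. The function $v=|\zeta|^{-b}\Delta_\zeta\phi$ is of class $C^{1,\epsilon}$, and it is bounded in $C^1$ uniformly in $\zeta$. The functions $|\zeta|^{-b}\Delta_\zeta\mathbf n$ and $|\zeta|^{-b}\Delta_\zeta g$ are uniformly bounded in $C^\epsilon$. Taking differences in \eqref{e:pulled} gives
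\[
\Div\big((B[\nabla v]+F)\nabla U\big)=0\ \text{ in }\K,\qquad\tilde\nu_\pm\cdot\nabla v=G_\pm\ \text{ on the faces},
\]
where $B,\tilde\nu_\pm,F,G_\pm$ are uniformly bounded in $C^\epsilon$. The derivatives in $p$, at $(e_1,e_n)$, of $(\det P)P^{-1}P^{-T}$ and $|P^{-T}\nu_\pm|$ are $B_0$ and $-(\nu_\pm\cdot e_1)\nu_\pm$. We divide the boundary condition by $-\nu_\pm\cdot e_1\neq0$. Then, given $\eta>0$, we have $|B-B_0|+|\tilde\nu_\pm-\nu_\pm|\le\eta$ in a small ball, for small $\zeta$.

Let $\psi$ be a cutoff function for this ball. Then $\psi v$ solves the problem of Lemma \ref{l:schauder} with data
\begin{gather*}
\tilde F=(B-B_0)[\nabla(\psi v)]-vB[\nabla\psi]+\psi F,\qquad\tilde H=\nabla\psi\cdot(B[\nabla v]+F)\nabla U,\\
\tilde G_\pm=(\nu_\pm-\tilde\nu_\pm)\cdot\nabla(\psi v)+v\,\tilde\nu_\pm\cdot\nabla\psi+\psi G_\pm .
\end{gather*}
Hence $[\nabla(\psi v)]_\epsilon\le C\eta[\nabla(\psi v)]_\epsilon+C_\eta$. For small $\eta$, this bounds $[\nabla v]_\epsilon$ near $0$ uniformly in $\zeta$. In particular, $|\Delta_\zeta^2\nabla\phi|\le C|\zeta|^{b+\epsilon}$. Since $b+\epsilon<1$, iterating the identity $2\Delta_\zeta=\Delta_{2\zeta}-\Delta_\zeta^2$ gives \eqref{e:induct} with $b+\epsilon$ in place of $b$.

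After finitely many steps we reach $b=\alpha$. Thus $D\Phi=P(\nabla\phi,\mathbf n)$ is $C^\alpha$ along the edge. Near $0$, the set $\cR$ is the image of the edge under $\Phi$, so it is a $C^{1,\alpha}$ submanifold. \qed

\section{Containment and Examples}\label{s:contain}

\subsection{Proof of Theorem \ref{t:main}(3)}

Let $\gamma<\gamma_*$. Blow-ups are minimizers, so $\cD=\emptyset$ by Lemma \ref{l:threshold}. If $n=2$, then $\cS=\cR$ and we are done. Let $n\ge3$, and let $\epsilon(n,\gamma,\alpha)>0$ be as in the claim below.

By Lemma \ref{l:scale}, there is $r_1(n,\gamma,\alpha,M,\epsilon_0)$ such that for each $x\in\cS\cap B_1$, the function $u_{x,r_1}$ is a minimizer in $B_{10}$ whose hypersurface has $[\Gamma]_\alpha\le\epsilon$. By Theorem \ref{t:AC}(1), its energy and supremum in $B_2$ are at most $C(n,\gamma)$. We cover $\cS\cap B_1$ by $Cr_1^{-n}$ such balls $B_{r_1}(x)$. By Theorem \ref{t:known}(i) with $j=n-3$, it suffices to prove the following claim for these rescaled functions: if $\epsilon$ is small, then
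\[
(\cS\setminus\cR)\cap B_1\subset\cS^{n-3}_\epsilon .
\]

Suppose not. Then there are minimizers $u_j$ with $[\Gamma_j]_\alpha\le1/j$, and contact points $x_j\in B_1\setminus\cR$, such that $u_j$ is $(n-2,1/j)$-symmetric in some ball $B_{r_j}(x_j)\subset B_2$. After rotations, a subsequence of $(u_j)_{x_j,r_j}$ converges uniformly in $\overline{B_1}$ to a minimizer $v$ of $J_0$. By Lemma \ref{l:nondeg} and Theorem \ref{t:AC}(1), $cr^\beta\le\sup_{B_r}v\le Cr^\beta$ for $r\le1$. In particular, the normalizing factors in the definition of symmetry have a positive limit. So $v$ is an $L^2(B_1)$ limit of homogeneous functions invariant along $(n-2)$-planes, and it has the same two properties. The growth bounds show that its degree is $\beta$. By Lemmas \ref{l:class} and \ref{l:threshold}, $v$ is a wedge. Lemma \ref{l:decay}, applied to $(u_j)_{x_j,r_j/2}$, gives $x_j\in\cR$ for large $j$. This is a contradiction. \qed

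\subsection{Proof of Lemma \ref{l:sharp}}

For (1), take $\Gamma=\{x_n=0\}$ and $u=D$, and use Lemma \ref{l:threshold}.

For (2), let $\Gamma$ agree with $\{x_n=\delta|x_2|^{1+\alpha}\}$ in $B_{10}$. Let $u_\delta$ be an absolute minimizer in $B_4$ with the boundary values of $U$. As $\delta\to0$, every limit of $u_\delta$ minimizes $J_0$ with these boundary values. By Lemma \ref{l:calib}(1) and (3), it equals $U$. For small $\delta$, Lemma \ref{l:nondeg} then shows that $\cS$ contains a point of the $x_1$-axis close to $0$. By Lemma \ref{l:decay}, this point lies in $\cR$, and its direction is within $\frac12$ of $e_1$. Near it, $\cR$ is a graph over the $y$-plane on which $x_n=\delta|x_2|^{1+\alpha}$. So $\cR$ is not $C^{1,\alpha'}$ for any $\alpha'>\alpha$.

For (3), let $\gamma=1$, $\Gamma=\{x_n=0\}$ and $c=6^{-1/2}$. The polynomial $p=c\big(\frac12(x_1^2+x_2^2)-x_n^2\big)$ is harmonic, and $x_n^2-|\nabla p|^2=-2cp$. If $v\ge0$ agrees with $p_+$ on the boundary of a ball $B$, then
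\[
J_0(v,B)\ge2\int_B\nabla p\cdot\nabla v-2c\int_{B\cap\{v>0\}}p\ \ge\ 2\int_B\nabla p\cdot\nabla p_+-2c\int_Bp_+=J_0(p_+,B).
\]
So $p_+$ is a minimizer. Its contact set is $\{x_1=x_2=x_n=0\}$. At each contact point its only blow-up is $p_+$, which is not invariant along any $(n-2)$-plane. \qed

\end{document}
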